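\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\numberwithin{equation}{section}
\newcommand\RR{\mathbb{R}}
\newcommand\TT{\mathbb{T}}
\newcommand\del{\partial}
\newcommand\eps{\epsilon}
\newcommand\Ncal{\mathcal N}
\newcommand\Lcal{\mathcal L}
\newcommand\mm{\mathfrak m}
\newcommand\ee{\mathfrak e}
\newcommand\la{\langle}
\newcommand\ra{\rangle}
\newcommand\loc{{\rm loc}}
\newcommand\dv{\operatorname{div}}
\newcommand\step[1]{\medskip\noindent{\it #1}}
\begin{document}

\title[The two-dimensional Riemann problem with arbitrary data]
{The two-dimensional Riemann problem for the pressure-gradient system with arbitrary data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the two-dimensional Riemann problem for the pressure-gradient system of gas dynamics has a global self-similar weak solution for all bounded data with pressure bounded away from zero. The number, strength and position of the initial waves are arbitrary. The same holds in every sector with rigid walls, which covers shock reflection and diffraction by a wedge of any angle. The solution satisfies the entropy inequality, in which the specific volume may have a singular part carried by a vacuum set of zero area.

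The solution is a strong limit of self-similar flows with heat conduction. The proof rests on a relaxation structure, which gives uniform gradient bounds in the elliptic regime, and on a reduction of Young measures that allows hyperbolic, sonic and elliptic states at the same time.
\end{abstract}
\maketitle

\section{Introduction}

The pressure-gradient system arises from the Euler equations of gas dynamics when the convective terms are discarded. It retains shocks, rarefaction waves and vortex sheets, and is a standard model for wave interactions in two space dimensions \cite{ZhengBook}. It reads
\begin{equation}\label{PG}
u_t+\nabla p=0,\qquad E_t+\dv(pu)=0,\qquad E:=p+\tfrac12|u|^2,
\end{equation}
where $u=u(t,x)\in\RR^2$ is the velocity and $p=p(t,x)>0$ the pressure. Admissible shocks are selected by the entropy inequality
\begin{equation}\label{ent}
(\log p)_t+\dv u\geq0 .
\end{equation}
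For smooth solutions the specific volume $w=-\log p$ satisfies $w_t-\dv u=0$ and $u_t-\nabla\sigma(w)=0$ with $\sigma(w)=-e^{-w}$. Thus \eqref{PG} is a two-dimensional form of the system of elastodynamics, in which the energy, rather than $w$, is conserved across shocks.

In the Riemann problem the data depend on the polar angle only,
\begin{equation}\label{data}
(p,u)(0,x)=(p_0,u_0)(\theta),
\end{equation}
and one looks for a solution depending on $\xi=x/t$. The equations in $\xi$ are hyperbolic where $p<|\xi|^2$ and elliptic where $p>|\xi|^2$, and neither region is known in advance. Our aim is to prove, with no restriction on the size or the geometry of the data,
\begin{enumerate}
\item the existence of self-similar approximations with heat conduction, together with bounds independent of the conductivity, and
\item their strong convergence to a solution of \eqref{PG}, \eqref{data} in the whole plane.
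\end{enumerate}

The main result is Theorem~\ref{main}. In Section~2 we state it and reduce the approximate problem to one equation for the pressure. Section~3 gives existence and energy bounds for this equation. The local wave speed is not known to be bounded, so no domain of dependence argument is available. In Section~4 we rewrite the equation as a relaxation system and deduce a uniform gradient bound on the set $p\geq9|\xi|^2$. This bound replaces a maximum principle: it allows us to cut off entropies that grow exponentially with the pressure. Section~5 contains the compactness argument, which uses an explicit entropy kernel whose primitive traces a convex curve. We pass to the limit in Section~6 and treat wedges in Section~7.

Self-similar regularizations of the Riemann problem were developed by Dafermos \cite{Dafermos73}. Joseph and LeFloch \cite{JL} applied them to one-dimensional elastodynamics and phase dynamics with physical viscosity and capillarity, for large data and in the hyperbolic-elliptic regime. Their strategy is our starting point: put the dissipation in one equation only, eliminate the velocity, and work first away from the origin, where the reduced equation is singular. Total variation bounds, their main tool, are not available in two dimensions.

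For \eqref{PG}, the four-quadrant configurations were classified by Zhang, Li and Zhang \cite{ZLZ}. Global solutions have been constructed for particular configurations: expansion into vacuum \cite{DaiZhang,LeiZheng}, interactions of rarefaction waves \cite{Bang}, regular reflection by a steep ramp \cite{Zheng06}, and the interaction of two shocks with two vortex sheets, by Chen, Wang and Zhu \cite{CWZ}. For potential flow see \cite{ChenFeldman,CCHLW}, and for a survey see \cite{ChenSurvey}. These works start from a known wave pattern and solve a characteristic or free boundary problem, and they describe the solution in much more detail than we do. We know of no earlier existence theorem for \eqref{PG}, \eqref{data} with general data, even of small amplitude.

Compensated compactness \cite{Murat,Tartar,DiPerna} was introduced into transonic flow by Morawetz \cite{Morawetz}, who assumed pointwise bounds on the approximate solutions; see also Chen, Slemrod and Wang \cite{CSW}. Our treatment of elliptic states follows her use of separated entropies. Our treatment of hyperbolic states draws on Serre's entropies supported in half-planes \cite{Serre}, on the kinetic kernels of Lions, Perthame and Tadmor \cite{LPT}, and on the idea of Lions, Perthame and Souganidis \cite{LPS} of examining the commutation relation near the diagonal. The relative energy of Section~3 goes back to Dafermos \cite{Dafermos79}.

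\section{The Riemann problem in the plane}

We will prove the following result.

\begin{theorem}[Riemann problem with arbitrary data]\label{main}
Let $p_0,u_0$ be bounded measurable functions of $\theta$ with $\inf p_0>0$. Then there exist functions $p,u\in L^2_\loc(\RR^2)$, with $p>0$ a.e., $\log p\in L^1_\loc(\RR^2)$ and $p\in L^r_\loc(\RR^2\setminus\{0\})$ for all $r<\infty$, having the following properties.
\begin{enumerate}
\item[(a)] $(p,u)(x/t)$ solves \eqref{PG} in the sense of distributions in $(0,\infty)\times\RR^2$.
\item[(b)] As $t\to0$, $p(x/t)\to p_0$ and $\log p(x/t)\to\log p_0$ in $L^1_\loc(\RR^2)$, and $u(x/t)\to u_0$ in $L^2_\loc(\RR^2)$. If the data have bounded variation in $\theta$, then $pu$ is locally integrable up to $t=0$, so that the usual weak formulation of the Cauchy problem holds.
\item[(c)] There is a Radon measure $\mm\geq0$, concentrated on the vacuum set
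$$
\mathcal V:=\Big\{\xi\neq0:\ \liminf_{h\to0}h^{-2}\int_{|\xi'-\xi|<h}p\,d\xi'=0\Big\},
$$
such that the specific volume $w:=-\log p+\mm$ satisfies
\begin{equation}\label{entxi}
\dv_\xi(u+\xi w)-2w\geq0\qquad\text{in }\mathcal D'(\RR^2).
\end{equation}
\end{enumerate}
\end{theorem}

Inequality \eqref{entxi} is the self-similar form of $-w_t+\dv u\geq0$. The set $\mathcal V$ has zero area, and \eqref{ent} holds exactly in every open set on which $p$ is bounded away from zero. In particular, every shock between states of positive pressure is compressive. The measure $\mm$ plays the role of the cavities in Lagrangian gas dynamics \cite{Wagner}.

We use the variables $\tau=1/|\xi|$ and $\theta\in\TT=\RR/2\pi\mathbb Z$, and we denote by $a,b$ the radial and angular components of $u$. Away from the origin, \eqref{PG} and \eqref{ent} become
\begin{gather}
(a-\tau p)_\tau+p=0,\qquad b_\tau+p_\theta=0,\label{mom}\\
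(E-\tau pa)_\tau+(pb)_\theta+2pa=0,\label{en}\\
(\log p-\tau a)_\tau+b_\theta+2a\geq0 .\label{entp}
\end{gather}
For smooth functions satisfying \eqref{mom}, the left-hand sides of \eqref{en} and \eqref{entp} equal $\Ncal$ and $\Ncal/p$, where
$$
\Ncal:=(1-\tau^2p)\,p_\tau+p\,(a+b_\theta).
$$

Let $n$ be a large integer and set
$$
\tau_0=1/n,\qquad T=n,\qquad \eps=n^{-12},\qquad \delta=n^{-4}.
$$
Let $U_0^n=(p_0^n,a_0^n,b_0^n)$ be the mollification of $U_0=(p_0,a_0,b_0)$ at scale $1/n$. On $Q=[\tau_0,T]\times\TT$ we solve \eqref{mom} exactly by putting
\begin{equation}\label{ab}
\Xi:=\int_{\tau_0}^\tau p\,d\sigma,\qquad a=a_0^n+\tau p-\Xi,\qquad b=b_0^n-\Xi_\theta .
\end{equation}
The pressure is to be determined from
\begin{equation}\label{reg}
\begin{gathered}
\Ncal=\eps\tau^{-2}\Lambda p+S,\\
\tfrac34\eps p_\tau=p-p_0^n\ \text{ at }\tau=\tau_0,\qquad p=1\ \text{ at }\tau=T,
\end{gathered}
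\end{equation}
where
\begin{gather*}
\Lambda p:=\tfrac34\tau^2p_{\tau\tau}+p_{\theta\theta}-\tfrac12p,\qquad
S:=\tau^{-3}(\delta-\tau^2p)_+\,q_+,\\
q:=\tau\big(\tfrac34\tau^2p_\tau-\tfrac12\tau p-a-b_\theta\big).
\end{gather*}
The term $\eps\tau^{-2}\Lambda p$ is an anisotropic heat conduction. The heat source $S\geq0$ acts only where $p<n^{-2}$. The coefficients are chosen so that, by \eqref{mom},
\begin{equation}\label{qid}
(q/\tau)_\tau=\Lambda p,\qquad \Ncal=(1-\tfrac14\tau^2p)\,p_\tau-\tfrac12\tau p^2-pq/\tau .
\end{equation}
The index $n$ on the solution is omitted until Section~6. We write $\|\cdot\|$ for the norm of $L^2(\TT)$.

\section{Self-similar flows with heat conduction}

A \emph{reference state} is a smooth function $\bar U=(\bar p,\bar a,\bar b)$ of $\theta$ which either equals $(1,0,0)$ or obeys the same pointwise upper and lower bounds as $U_0$. We set $\hat p=p-\bar p$, $\hat a=a-\bar a$, $\hat b=b-\bar b$ and
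$$
\eta_0:=\hat p-\bar p\log(p/\bar p),\qquad \eta:=\eta_0+\tfrac12(\hat a^2+\hat b^2).
$$
The choice $\bar U=(1,0,0)$ is marked by a star. The entropy production is
$$
d:=\eps\tau^{-2}\,\frac{\frac34\tau^2p_\tau^2+p_\theta^2}{p^2}+\frac Sp .
$$

\begin{theorem}[Existence and energy bounds]\label{exist}
For large $n$, problem \eqref{ab}--\eqref{reg} has a positive solution $p\in C^{2,1/2}(Q)$. There are constants $C$ and $\tau_1\in(0,1)$, depending only on the bounds of the data, such that for $\tau_0\leq\tau\leq\tau_1$
\begin{gather}
\int_\tau^T\!\!\int_\TT\big(\sigma^{-3}\eta^*+\sigma^{-2}d\big)\,d\theta\,d\sigma\leq C\tau^{-2},\label{E1}\\
\|\Xi(\tau)\|^2\leq C\tau,\qquad \tau_0\|p(\tau_0)\|+\int_{\tau_0}^{\tau_1}\sigma\|p\|^2d\sigma\leq C.\label{E2}
\end{gather}
Moreover, for each reference state and all large $n$, in the same range of $\tau$,
\begin{equation}\label{E3}
\begin{aligned}
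\int_\TT\big(\eta_0+\tfrac12\hat b^2\big)\,d\theta+2\int_{\tau_0}^\tau\sigma\|\hat p\|^2d\sigma
&\leq\int_\TT\eta(U_0^n)\,d\theta+\tfrac12\tau^2\|\hat p\|^2\\
&\quad+C\sqrt\tau+C\|\bar U\|_{C^1}\tau+\tfrac34\eps\frac{d}{d\tau}\int_\TT\eta_0\,d\theta .
\end{aligned}
\end{equation}
\end{theorem}

Summing \eqref{E1} over dyadic intervals and using $(\Xi/\tau)_\tau=(a-a_0^n)/\tau^2$, we also obtain, for every fixed $\tau_2$,
\begin{equation}\label{E4}
\int_{\tau_0}^{\tau_2}\!\!\int_\TT\big(\eta^*+\tau p^2\big)\,d\theta\,d\tau\leq C(\tau_2).
\end{equation}

\begin{proof}
\step{Step 1. Relative energy identities.} A direct computation from \eqref{mom} gives
\begin{equation}\label{rel}
(\eta-\tau\hat p\hat a)_\tau+2\hat p\hat a+(\hat p\hat b)_\theta=\frac{\hat p}{p}\,\Ncal-\hat p(\bar a+\bar b_\theta)-\hat b\,\bar p_\theta .
\end{equation}
The function $\Phi:=\hat a-\tau\hat p=a_0^n-\bar a+\tau\bar p-\Xi$ satisfies $\Phi_\tau=-\hat p$. Hence
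\begin{equation}\label{Phi}
\eta-\tau\hat p\hat a=\eta_0+\tfrac12(\hat b^2+\Phi^2-\tau^2\hat p^2),\qquad 2\hat p\hat a=2\tau\hat p^2-(\Phi^2)_\tau .
\end{equation}
Since $\eta_0$ is convex in $p$ with derivative $\hat p/p$, it follows that
\begin{equation}\label{bdry}
\eta-\tau\hat p\hat a-\frac{\hat p}{p}(p-p_0^n)\leq\eta(U_0^n)+C\tau_0-\tfrac12\tau_0^2\hat p^2\qquad\text{at }\tau=\tau_0 .
\end{equation}

\step{Step 2. Existence for fixed $n$.} Constants in this step may depend on $n$. Put
\begin{align*}
\Lambda_0p&:=\Lambda p-\tfrac32\tau p_\tau+\tfrac12p=\tfrac34\tau^4(\tau^{-2}p_\tau)_\tau+p_{\theta\theta},\\
F&:=\big(\tau^2-\tfrac14\tau^4p-\tfrac32\eps\tau\big)p_\tau+p_+\big(\tfrac12\eps-\tfrac12\tau^3p-\tau q\big)-\tau^2S .
\end{align*}
We regard $F$ as a function of $(\tau,p,p_\tau,q)$. It is Lipschitz and nonincreasing in $q$. By \eqref{qid}, for $p>0$ the equation in \eqref{reg} is $\eps\Lambda_0p=F$.

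Given $p\in C^{1,1/2}(Q)$ and $\lambda\in[0,1]$, solve for each $\theta$ the ordinary differential equation
\begin{equation}\label{ode}
\begin{aligned}
(q/\tau)_\tau&=\lambda F/\eps+\tfrac32\tau p_\tau-\tfrac12p,\\
(q/\tau)|_{\tau_0}&=\lambda\tau_0^2(p-p_0^n)/\eps-\tfrac32\tau_0p-a_0^n-\del_\theta b_0^n .
\end{aligned}
\end{equation}
Then $F\in C^{1/2}(Q)$. Let $\tilde p\in C^{2,1/2}(Q)$ solve the linear problem $\eps\Lambda_0\tilde p=\lambda F$, with $\frac34\eps\tilde p_\tau=\lambda(\tilde p-p_0^n)$ at $\tau_0$ and $\tilde p=1$ at $T$. The map $(p,\lambda)\mapsto\tilde p$ is continuous and compact into $C^{1,1/2}(Q)$, and $\tilde p\equiv1$ for $\lambda=0$. At a fixed point, $q$ agrees with the function of Section~2, since both solve $(q/\tau)_\tau=\Lambda p$ with the same value at $\tau_0$. By the Leray--Schauder theorem \cite[Theorem 11.6]{GT}, it is enough to show that fixed points with $\lambda>0$ are positive and bounded uniformly in $\lambda$.

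A nonpositive minimum of $p$ cannot occur at $\tau_0$, where the boundary condition would give $p_\tau<0$. It cannot occur in the interior either, by the strong maximum principle, because $F\leq c_1p_\tau+c_2p_+$ with bounded $c_1,c_2$. Thus $p>0$.

Multiply $\eps\Lambda_0p=\lambda F$ by $\tau^{-4}(1-1/p)$ and integrate over $Q$. Using \eqref{rel} and \eqref{bdry} with $\bar U=(1,0,0)$, and dropping nonnegative boundary terms, we get
\begin{multline*}
\eps\iint\frac{\frac34\tau^2p_\tau^2+p_\theta^2}{\tau^4p^2}\\
+\lambda\iint\Big(\frac{2\eta^*}{\tau^3}-\frac{9\eps\eta_0^*}{2\tau^4}+\frac{(1/p-1)S}{\tau^2}+\frac{\eps(p-1)}{2\tau^4}\Big)\leq C .
\end{multline*}
The second integral is bounded below, so $\log p$ is bounded in $H^1(Q)$. By Trudinger's inequality, $p$ is bounded in every $L^r$ with $r<\infty$. Hence $\nabla p$ is bounded in every $L^s$ with $s<2$, and the trace of $p$ in every $L^r(\TT)$.

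Since $F$ is nonincreasing in $q$, \eqref{ode} gives $|q/\tau|_\tau\leq C(1+p)(|p_\tau|+p)$. So $\max_\tau|q|$, and then $F$, are bounded in every $L^s$ with $s<2$. The $W^{2,s}$ estimate now bounds $\nabla p$ in every $L^r$. Repeating the argument bounds $p$ in every $W^{2,r}$, and so in $C^{1,1/2}$.

\step{Step 3. Uniform bounds.} Define
$$
H(\tau):=\int_\TT\big(\eta-\tau\hat p\hat a-\tfrac34\eps\,\del_\tau\eta_0\big)\,d\theta .
$$
Insert \eqref{reg} in \eqref{rel} and integrate in $\theta$. Since $p\leq\bar p/2$ on the support of $S$, we find
\begin{equation}\label{Hp}
H'+2\int_\TT\hat p\hat a+\frac12\int_\TT\bar p\,d\leq C_{\bar U}\,\eps\tau^{-2}-\int_\TT\big(\hat p(\bar a+\bar b_\theta)+\hat b\,\bar p_\theta\big).
\end{equation}
By the boundary condition, $H(\tau_0)$ is the integral of the left-hand side of \eqref{bdry}.

Take $\bar U=(1,0,0)$. Then the last integral in \eqref{Hp} vanishes and $H(T)\geq0$. We have
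$$
(\tau^{-2}H)'=\tau^{-2}\Big(H'+2\int_\TT\hat pa\Big)-2\tau^{-3}\int_\TT\eta^*+\tfrac32\eps\tau^{-3}\frac d{d\tau}\int_\TT\eta_0^* .
$$
Integrate from $\tau$ to $T$, the last term by parts. As $\eps/\tau_0$ is small, this yields
\begin{equation}\label{in}
\int_\tau^T\!\!\int_\TT\big(\sigma^{-3}\eta^*+\tfrac12\sigma^{-2}d\big)\leq\tau^{-2}\big(H(\tau)+1\big).
\end{equation}
In particular $H\geq-1$, and \eqref{bdry} bounds $\tau_0\|p(\tau_0)\|$. Integrating \eqref{Hp} from $\tau_0$ to $\tau\leq1$ and using \eqref{Phi}, we also get
\begin{equation}\label{out}
H(\tau)+2\int_{\tau_0}^\tau\sigma\|\hat p\|^2d\sigma\leq C+C\|\Xi(\tau)\|^2 .
\end{equation}

Let $N(\tau):=2+\max_{[\tau_0,\tau]}H\geq1$. By \eqref{in}, $\int_s^{2s}\!\int_\TT\eta^*\leq8sN(\tau)$ for $\tau_0\leq s\leq\tau$. A dyadic sum gives $\|\Xi(2\tau)\|_{L^1}\leq C\tau N$, and there is $\sigma\in[\tau,2\tau]$ with $\|b(\sigma)\|_{L^1}\leq CN$. The function $\Xi$ is nonnegative and increasing in $\tau$, and $\Xi_\theta=b_0^n-b$. Therefore
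$$
\|\Xi(\tau)\|^2\leq\|\Xi(\sigma)\|_{L^1}\|\Xi(\sigma)\|_{L^\infty}\leq C\tau N(\tau)^2 .
$$
With \eqref{out} this gives $N\leq C_1(1+\tau N^2)$, where we may assume $N(\tau_0)\leq C_1$. Since $N$ is continuous, $N\leq2C_1$ for $\tau\leq\tau_1:=1/(5C_1^2)$. Now \eqref{E1} and \eqref{E2} follow from \eqref{in} and \eqref{out}.

Finally, for a general reference state, integrate \eqref{Hp} from $\tau_0$ to $\tau\leq\tau_1$ and use \eqref{Phi} and \eqref{bdry}. By \eqref{E2}, $\|\Phi(\tau)\|^2-\|\Phi(\tau_0)\|^2\leq C\sqrt\tau$. By \eqref{E1}, the last term of \eqref{Hp} contributes at most $C\|\bar U\|_{C^1}\tau$. This proves \eqref{E3}.
\end{proof}

\section{Uniform bounds in the elliptic regime}

From now on we also use the variables
$$
\ell=\log\tau,\qquad P=\tau^2p,\qquad A=\tau a,\qquad B=\tau b,\qquad \mu=\eps/\tau\leq n\eps,
$$
and $\nabla=(\del_\ell,\del_\theta)$. The sonic line is $P=1$. The equations become
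\begin{equation}\label{auto}
\begin{aligned}
B_\ell+P_\theta&=B,\\
(1-P)P_\ell+PB_\theta&=2P(1-P)-PA+\Sigma+\mu\Lcal P,
\end{aligned}
\end{equation}
where $\Sigma=(\delta-P)_+q_+$ and
$$
q=\tfrac34P_\ell-2P-A-B_\theta,\qquad \Lcal P=\tfrac34P_{\ell\ell}+P_{\theta\theta}-\tfrac{15}4P_\ell+4P=q_\ell-q .
$$
By \eqref{E1}, $\mu|\nabla P|^2/P^2$ and $\Sigma/P$ are bounded in $L^1_\loc(\RR\times\TT)$. As $P<\delta$ on the support of $\Sigma$, we have $\Sigma\to0$ in $L^1_\loc$.

\begin{theorem}[Gradient bounds]\label{grad}
As $n\to\infty$, the function $f:=\max(P,9)^{1/4}$ is bounded in $H^1_\loc(\RR\times\TT)$, and $\mu|\nabla P|^2+\mu|\nabla P||\nabla B|$ is bounded in $L^1_\loc(\RR\times\TT)$. In particular, $P$ is bounded in $L^r_\loc$ for every $r<\infty$.
\end{theorem}

\begin{proof}
\step{Step 1. A relaxation system.} Set
$$
G:=P-\tfrac18P^2,\qquad Y:=G-\mu q,\qquad R:=Pq+\Sigma .
$$
Since $(\mu q)_\ell=\mu\Lcal P$, the second equation in \eqref{auto} gives
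\begin{equation}\label{relax}
G_\ell=\mu\Lcal P+R+2P,\qquad Y_\ell=R+2P,\qquad q=(G-Y)/\mu .
\end{equation}
Note that $R=\max(P,\delta)\,q$ where $q>0$. At $\ell_0=\log\tau_0$ the boundary condition reads
$$
\mu q=P-\tau_0^2p_0^n-\tfrac32\mu P-\eps(a_0^n+\del_\theta b_0^n).
$$
Hence, for large $n$,
\begin{equation}\label{Y0}
|\mu q|\leq1+P,\qquad -1-P^2\leq Y\leq1\qquad\text{at }\ell=\ell_0 .
\end{equation}

\step{Step 2. The bound on $f$.} Let $\Psi\in C^2(\RR)$ be convex, with $\Psi=0$ on $[0,\infty)$ and $\Psi''(Y)=|Y|^{-5/4}$ for $Y\leq-1$. Then $\Psi'$ and $\Psi''$ are bounded. The function $g(P):=-\Psi'(G(P))$ is bounded and vanishes for $P\leq8$. Its derivative is bounded and nonnegative, and $g'\geq cP^{-3/2}$ for $P\geq9$. Put
$$
Z:=\frac{\Psi'(G)-\Psi'(Y)}{\mu},\qquad J:=\frac{\Psi(Y)-\Psi(G)-\Psi'(G)(Y-G)}{\mu}.
$$
Then $Z^2\leq CZq$, $0\leq J\leq\mu Zq$ and $J\leq C|q|$. If $Z\neq0$, then either $P>8$, or $G\geq0>Y$ and so $q>0$. In both cases $R=\max(P,\delta)\,q$. Consequently
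\begin{equation}\label{ZR}
Z(R+2P)\geq\tfrac12\delta Zq-CP .
\end{equation}

Differentiating $\mu J$ and using \eqref{relax}, we find $J_\ell-J+Z(R+2P)+q\,g_\ell=0$. Insert the expression for $q$, and add the identity $g'P_\theta^2=g_\theta(B-B_\ell)$. The result is
\begin{multline}\label{Cacc}
J_\ell-J+Z(R+2P)+g'\big(\tfrac34P_\ell^2+P_\theta^2\big)\\
=(gB_\theta)_\ell-(gB_\ell)_\theta+g_\theta B+g_\ell(2P+A).
\end{multline}

Fix $L\in\RR$ and $\chi\in C_c^\infty(-\infty,L)$. Let $\tilde\chi$ be smooth and nonincreasing, equal to $1$ on $(-\infty,L]$ and to $0$ on $[L+1,\infty)$. The weight $\varphi(\ell):=\chi^2+\eps\tilde\chi^2$ satisfies $\varphi'^2\leq C\varphi$ and $\varphi'\leq C\eps^{-1/2}\varphi$. Multiply \eqref{Cacc} by $\varphi$ and integrate over $\ell\geq\ell_0$.

By \eqref{Y0} and \eqref{E2}, the boundary terms at $\ell_0$ are bounded by
$$
C\eps\int_\TT(|q|+|B_\theta|)\,d\theta\leq C\tau_0\int_\TT(1+P)\,d\theta\leq C .
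$$
The remaining terms in $J$ satisfy
$$
(\varphi'+\varphi)J\leq Cn\eps^{1/2}\varphi Zq\leq\tfrac12\delta\varphi Zq
$$
for large $n$, so they are absorbed by \eqref{ZR}. After integration by parts, the right-hand side contributes
$$
\iint\big((\varphi'+\varphi)g_\theta B+\varphi g_\ell(2P+A)\big)
\leq\frac12\iint\varphi g'|\nabla P|^2+C\iint_{\ell\leq L+1}(A^2+B^2+P^2).
$$
The last integral and $\iint\varphi P$ are bounded by \eqref{E4}. Thus $\iint\varphi g'|\nabla P|^2\leq C$. This shows that $f$ is bounded in $H^1_\loc$, and also that
\begin{equation}\label{crude}
\|f\|_{H^1([\ell_0,L]\times\TT)}\leq C\eps^{-1/2}.
\end{equation}

\step{Step 3. A bound on $Y$.} If $Y\geq4$, then $q\leq-2$ because $G\leq2$, and so $Y_\ell=P(q+2)\leq0$. Hence $Y\leq4$ everywhere. Where $Y<G$ we have $Y_\ell\geq\delta(G-Y)/(n\eps)$, and $G\geq-P^2$. Therefore the negative part of $Y$ obeys
\begin{equation}\label{Yminus}
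Y_-(\ell)\leq\max_{[\ell_1,\ell]}P^2+e^{-n^7(\ell-\ell_1)}\,Y_-(\ell_1),\qquad \ell_0\leq\ell_1\leq\ell .
\end{equation}
For any interval $I$ of length at least one, Sobolev's inequality gives
$$
\int_\TT\max_IP^4\,d\theta\leq\iint_{I\times\TT}\big(f^{16}+16f^{15}|f_\ell|\big)\leq C\|f\|^{16}_{H^1(I\times\TT)},
$$
with $C$ independent of $I$. Fix $\ell_1\in\RR$. Applying \eqref{Yminus} between $\ell_0$ and $\ell_1$, together with \eqref{Y0} and \eqref{crude}, we get $\|Y_-(\ell_1)\|\leq C\eps^{-4}=Cn^{48}$. A second application of \eqref{Yminus} bounds $\|Y_-(\ell)\|$ locally uniformly for $\ell\geq\ell_1+1$. So $Y$ is bounded in $L^2_\loc$.

\step{Step 4. The dissipation.} By \eqref{relax},
$$
\tfrac12(Y^2-G^2)_\ell+\mu q(R+2P)=-\mu G\,\Lcal P .
$$
Multiply by $\chi^2$ and integrate. The terms containing $GP_\ell$ are integrated by parts once more and are $O(\eps\iint(1+P^3))$. Since $q(R+2P)\geq\frac12Pq^2-2P$, we obtain
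$$
\iint\chi^2\mu\Big(\tfrac12Pq^2+\big(\tfrac14P-1\big)\big(\tfrac34P_\ell^2+P_\theta^2\big)\Big)\leq C .
$$
Together with the bound on $\mu|\nabla P|^2/P^2$, this bounds $\mu Pq^2+\mu(P+P^{-2})|\nabla P|^2$ in $L^1_\loc$. To conclude, note that $|\nabla B|\leq C(|\nabla P|+|q|+P+|A|+|B|)$ and $|\nabla P||q|\leq|\nabla P|^2/P+Pq^2$.
\end{proof}

\section{Compactness across the sonic line}

For $k\in\RR$ let $h_k$ be the power series solution of
\begin{equation}\label{hk}
Ph''+k^2(1-P)h=0,\qquad h(0)=0,\quad h'(0)=1 .
\end{equation}
It is entire in $P$ and $k^2$. The vectors
$$
U_k(P,B):=\big(h_k'(P),\,ik\,h_k(P)\big)\,e^{ikB}
$$
are entropy pairs for the principal part of \eqref{auto}. We write $U\times V=U_1V_2-U_2V_1$, and $\la\cdot\ra$ for the mean with respect to $\nu$. This section is independent of the previous ones.

\begin{theorem}[Reduction of Young measures]\label{reduce}
Let $\nu$ be a probability measure on $\{0<P\leq P^*,\ B\in\RR\}$, where $P^*<\infty$, such that
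\begin{equation}\label{comm}
\la U_k\times U_j\ra=\la U_k\ra\times\la U_j\ra\qquad\text{for all }k,j\in\RR .
\end{equation}
Then $\nu$ is a Dirac mass.
\end{theorem}

\begin{proof}
\step{Step 1. The case $\nu(P>1)>0$.} Taking $j=-k\neq0$ and writing $h=h_k$, we have
\begin{equation}\label{kk}
\la hh'\ra={\rm Re}\big(\la h'e^{ikB}\ra\la he^{-ikB}\ra\big).
\end{equation}
By Sturm's oscillation theorem there are arbitrarily large $k$ with $h_k(1)=0$. Consider such values of $k$.

Put $K=1/P-1$ and $\mathcal E=h'^2+k^2Kh^2$. On $(0,1)$ the function $\mathcal E$ is nonincreasing, $\mathcal E(0+)=1$, and $\mathcal E/K$ is nondecreasing. The first two facts give $|h'|\leq1$, $|h|\leq P$ and $|h''|\leq k^2$ on $[0,1]$. Thus $h'\geq1/2$ at $P=1/(2k^2)$, and the third fact gives $\mathcal E(1-1/k)\geq1/(8k^3)$. Gronwall's inequality for $h'^2+k^2h^2$ on $[1-1/k,1]$ then shows that $|h'(1)|\geq ck^{-3/2}$.

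Change the sign of $h$, if necessary, so that $h'(1)>0$. For $P>1$ we have $h''=k^2|K|h$. So $h$ and $h'$ are positive and strictly increasing there, and they grow exponentially in $k$ at each fixed $P>1$. Hence the integrals $I,I'$ of $h,h'$ over $\{P>1\}$ with respect to $\nu$ tend to infinity with $k$. Chebyshev's inequality for increasing functions and \eqref{kk} give
$$
\frac{II'}{\nu(P>1)}-1\leq\la hh'\ra\leq(I+1)(I'+1).
$$
Therefore $\nu(P>1)=1$. Now \eqref{kk} gives $\la hh'\ra\leq\la h\ra\la h'\ra$, which forces $P$ to be constant $\nu$-a.e. Applying \eqref{kk} with small $k$, we find $|\la e^{ikB}\ra|=1$, so $B$ is constant as well.

In the rest of the proof we assume $P\leq1$ $\nu$-a.e.

\step{Step 2. The entropy kernel.} Let $P=\sin^2\omega$ with $0<\omega\leq\pi/2$. For complex $z=x+iy$ put
$$
\mathcal S(z):=z+P\cot z .
$$
For $y>0$, the number $\mathcal S(z)$ is real exactly when $|\sin z|^2=P\sinh(2y)/(2y)$, that is, when
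$$
\sin^2x=P+\sum_{m\geq1}\Big(\frac P{2m+1}-\frac12\Big)\frac{(2y)^{2m}}{(2m)!}.
$$
All terms of the sum are negative. So this equation defines an arc $y=y(x)$, $|x|\leq\omega$, joining $-\omega$ to $\omega$. Its height decreases with $|x|$ and is bounded uniformly in $P$. The derivative $\mathcal S'=1-P/\sin^2z$ has only real zeros. Hence $\mathcal S$ maps the open arc diffeomorphically onto $(-\zeta,\zeta)$, where $\zeta=\omega+\sin\omega\cos\omega$. Note that $\zeta$ increases strictly with $P$, and $\zeta=\pi/2$ when $P=1$.

Let $M:=\pi-\arg\sin z$. Since $\cot M=-\tan x/\tanh y$, the angle $M$ increases from $0$ to $\pi$ along the arc, with positive derivative. From the equation of the arc we compute
$$
\sin^2M=\frac{y\sinh2y}{2P}-\sinh^2y=\sum_{m\geq1}\Big(\frac mP-1\Big)\frac{(2y)^{2m}}{2\,(2m)!}=:\varrho(y)^2 .
$$
The function $\varrho$ is the Euclidean norm of a sequence of nonnegative, convex, nondecreasing functions of $y\geq0$. So it is convex, and $\varrho'>0$ for $y>0$. Differentiating $\varrho(y)=\sin M$ twice gives
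\begin{equation}\label{concave}
-\frac{d^2y}{dM^2}\geq\frac{\sin M}{\varrho'(y)}>0 .
\end{equation}

Given a state $(P,B)$, put $s_\pm=B\pm\zeta$ and parametrize the arc by $s=B+\mathcal S(z)$. Define
$$
\Gamma(s):=(M,-y)\quad\text{for }s_-<s<s_+,
$$
extended by $(0,0)$ for $s\leq s_-$ and by $(\pi,0)$ for $s\geq s_+$. Let $\gamma:=\del_s\Gamma$. It is bounded in $L^1(\RR)$ uniformly in the state, and it is analytic in $(P,B,s)$ for $s_-<s<s_+$. By \eqref{concave}, $\Gamma$ traces a convex curve:
\begin{equation}\label{pos}
\gamma(s)\times\gamma(s')\geq0\qquad\text{for }s\leq s' .
\end{equation}

If $P<1$, then $\mathcal S''(-\omega)<0$. So $\mathcal S+\zeta=-v^2$ for a holomorphic coordinate $v$ near $-\omega$, which is real for real $z$ and analytic in $P$. The arc is given there by $v=i\sqrt{s-s_-}$. Hence $y={\rm Im}\,z$ and $M=-{\rm Im}\log(-\sin z)$ are odd analytic functions of $\sqrt{s-s_-}$, with positive leading coefficients. It follows that $\sqrt{s-s_-}\,\gamma(s)$ is analytic in $(P,B,s)$ up to $s=s_-$. Moreover, by \eqref{concave},
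\begin{equation}\label{edge}
\gamma\times\del_s\gamma=-M_s^3\,\frac{d^2y}{dM^2}\geq\frac{c(P)}{s-s_-}\qquad\text{for $s>s_-$ close to $s_-$},
\end{equation}
with $c(P)>0$. The symmetric statements hold at $s_+$.

We claim that
\begin{equation}\label{fourier}
\pi U_k=\int_\RR e^{iks}\gamma(s)\,ds .
\end{equation}
Let $\mathcal I(P):=\oint_{|z|=1}e^{ik\mathcal S(z)}dz$. From $\oint\mathcal S'e^{ik\mathcal S}dz=0$ and $\mathcal S'=1-P-P\cot^2z$ we see that $\mathcal I$ solves the equation in \eqref{hk}. Also $\mathcal I(0)=0$ and $\mathcal I'(0)=-2\pi k$, so $\mathcal I=-2\pi kh_k$. Deform the circle into the union of the arc and its mirror image. With the arc oriented from $-\omega$ to $\omega$, this gives
$$
\mathcal I=-2i\int e^{ik\mathcal S}dy,\qquad \mathcal I'=ik\oint e^{ik\mathcal S}\,d\log\sin z=-2k\int e^{ik\mathcal S}dM ,
$$
which is \eqref{fourier}.

Set $V(s):=\la\gamma(s)\ra$. By \eqref{comm}, \eqref{fourier} and the uniqueness of Fourier transforms,
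\begin{equation}\label{VV}
V(s)\times V(s')=\la\gamma(s)\times\gamma(s')\ra\qquad\text{for a.e. }(s,s').
\end{equation}

\step{Step 3. The support is bounded.} Let $\sigma_-$ be the essential infimum of $s_-$, and $\sigma_+$ the essential supremum of $s_+$. For $\sigma_-<s_1<s_2<\sigma_+$ put
$$
e_1:=\la\Gamma(s_1)\ra,\qquad e_2:=\la(\pi,0)-\Gamma(s_2)\ra .
$$
Both vectors have a positive first component. The second component of $e_2$ is nonnegative. That of $e_1$ is negative for suitable $s_1$ arbitrarily close to $\sigma_-$, because its integral over $(-\infty,s)$ is negative for every $s>\sigma_-$. For such $s_1$ we have $e_1\times e_2>0$.

On the other hand, \eqref{VV} gives $e_1\times e_2=\la\Gamma(s_1)\times((\pi,0)-\Gamma(s_2))\ra$. So some state has $s_-<s_1$ and $s_+>s_2$, whence $s_2-s_1<\pi$. We conclude that $\sigma_+-\sigma_-\leq\pi$. In particular, for $\nu$-a.e. state, if $s_-$ or $s_+$ lies in the open interval $(\sigma_-,\sigma_+)$, then $P<1$.

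\step{Step 4. A one-sided estimate near the diagonal.} Fix $0\leq\chi\in C_c^\infty(\sigma_-,\sigma_+)$. Choose $s_1,s_2$ as above, with $\operatorname{supp}\chi\subset(s_1,s_2)$ and $e_1\times e_2>0$. For $\nu$-a.e. state we can write
\begin{equation}\label{alphabeta}
\begin{aligned}
\chi(s)\,\gamma(s)\times\big((\pi,0)-\Gamma(s_2)\big)&=(s-s_-)_+^{-1/2}\,\alpha(s),\\
\chi(s)\,\Gamma(s_1)\times\gamma(s)&=(s_+-s)_+^{-1/2}\,\beta(s),
\end{aligned}
\end{equation}
where $\alpha,\beta$ are nonnegative, bounded and Lipschitz on $\RR$, uniformly in the state.

Indeed, the sign comes from \eqref{pos}. The first expression vanishes identically unless $s_+\geq s_2$ and $s_-\leq\max\operatorname{supp}\chi$. The states that satisfy these conditions and $\sigma_-\leq s_-<s_+\leq\sigma_+$ form a compact subset of $(0,1]\times\RR$. For them, $\operatorname{supp}\chi$ stays away from $s_+$, and it contains $s_-$ only if $P<1$. So the bounds for $s\geq s_-$ follow from the analyticity proved in Step~2, and we extend $\alpha$ by a constant to $s<s_-$. The second expression is symmetric.

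Take $\alpha,s_-$ from one state and $\beta,s_+$ from another. For $h\in\RR$ put $L=s_+-s_--h$ and
\begin{align*}
\mathcal C(h)&:=\int(s-s_-)_+^{-1/2}\alpha(s)\,(s_+-s-h)_+^{-1/2}\beta(s+h)\,ds\\
&\phantom{:}=\mathbf 1_{L>0}\int_0^1\frac{\alpha(s_-+rL)\,\beta(s_-+h+rL)}{\sqrt{r(1-r)}}\,dr .
\end{align*}
The last integral is nonnegative and Lipschitz in $h$, and the factor $\mathbf 1_{L>0}$ is nonincreasing in $h$. Therefore
\begin{equation}\label{semi}
\mathcal C(h)-\mathcal C(-h)\leq Ch\qquad\text{for }h>0 .
\end{equation}

By \eqref{VV}, the means of the two expressions in \eqref{alphabeta} are $\mathbf a:=\chi\,V\times e_2$ and $\mathbf b:=\chi\,e_1\times V$. Expanding $V$ in the basis $e_1,e_2$ gives
$$
(e_1\times e_2)\,\chi(s)\chi(s+h)\,V(s)\times V(s+h)=\mathbf a(s)\mathbf b(s+h)-\mathbf b(s)\mathbf a(s+h).
$$
The integral in $s$ of the right-hand side is the mean of $\mathcal C(h)-\mathcal C(-h)$ with respect to $\nu\otimes\nu$. By \eqref{VV} and \eqref{semi}, for a.e. $h>0$,
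$$
\Big\la\int\chi(s)\chi(s+h)\,\frac{\gamma(s)\times\gamma(s+h)}h\,ds\Big\ra\leq C .
$$
The integrand is nonnegative by \eqref{pos}. Letting $h\to0$, Fatou's lemma yields
$$
\Big\la\int_{s_-}^{s_+}\chi^2\,\gamma\times\del_s\gamma\,ds\Big\ra<\infty .
$$
By \eqref{edge}, the inner integral diverges if $\chi(s_-)>0$ or $\chi(s_+)>0$. Since $\chi$ is arbitrary, $s_-=\sigma_-$ and $s_+=\sigma_+$ $\nu$-a.e. These two numbers determine $(P,B)$.
\end{proof}

\section{The limit of vanishing heat conduction}

We now prove Theorem~\ref{main}. The approximate solutions carry the index $n$, and we pass to subsequences without comment. In Steps 1--4, local statements refer to $\{0<\tau<\infty\}\times\TT$.

\step{Step 1. Strong convergence.} Let $\alpha,\beta$ be smooth functions of $P\geq0$ with $\beta(0)=0$. By \eqref{auto}, the approximate solutions satisfy
\begin{equation}\label{pair}
\begin{aligned}
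\del_\ell(\alpha e^{ikB})&+\del_\theta(ik\beta e^{ikB})\\
&=e^{ikB}\Big(ik\alpha B+ik(\beta'-\alpha)P_\theta+\Big(\alpha'+k^2\frac{1-P}P\beta\Big)P_\ell\Big)\\
&\quad-k^2\psi\,\big(2P(1-P)-PA+\Sigma+\mu\Lcal P\big),
\end{aligned}
\end{equation}
where $\psi:=(\beta/P)e^{ikB}$. When $\psi$ is bounded, Theorem~\ref{grad} shows that
\begin{equation}\label{visc}
\psi\,\mu\Lcal P=-\mu\big(\tfrac34\psi_\ell P_\ell+\psi_\theta P_\theta\big)+o(1)\qquad\text{in }H^{-1}_\loc .
\end{equation}

For an integer $m\geq9$, let $\vartheta_m(P)$ be a cutoff equal to $1$ for $P\leq m$ and to $0$ for $P\geq m+1$. Take $\alpha=\vartheta_mh_k'$ and $\beta=\vartheta_mh_k$. By \eqref{hk}, the coefficients of $P_\theta$ and $P_\ell$ in \eqref{pair} vanish outside the band $m\leq P\leq m+1$. In this band $\nabla P^n$ is bounded in $L^2_\loc$. So the divergence of the bounded field $(\vartheta_mU_k)(P^n,B^n)$ is the sum of a sequence bounded in $L^1_\loc$ and a sequence tending to zero in $H^{-1}_\loc$. By Murat's lemma it is precompact in $H^{-1}_\loc$. By the div-curl lemma, the determinant of two such fields converges weakly to the determinant of their weak limits \cite{Murat,Tartar}.

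By \eqref{E1}, $\log P^n$ and $B^n$ are bounded in $L^1_\loc$. So $(P^n,B^n)$ generates a Young measure $\nu$ consisting of probability measures on $(0,\infty)\times\RR$. By Theorem~\ref{grad}, $\max(P^n,9)$ converges strongly. Hence at a.e. point $P$ is bounded on the support of $\nu$, and the cutoff is inactive for large $m$. This gives \eqref{comm} at a.e. point, first for rational $k,j$ and then for all $k,j$ by continuity. By Theorem~\ref{reduce},
$$
p^n\to p>0\quad\text{and}\quad b^n\to b\qquad\text{a.e.}
$$
Also $p^n\to p$ in every $L^r_\loc$, and $b^n\to b$ in $L^s_\loc$ for $s<2$.

The gradient $(\Xi^n_\tau,\Xi^n_\theta)=(p^n,b_0^n-b^n)$ is bounded in $L^6_\loc\times L^2_\loc$. By Poincar\'e's inequality, the mean oscillation of $\Xi^n$ on a rectangle with sides $\sqrt h$ in $\tau$ and $h$ in $\theta$ is $O(h^{1/4})$. So the functions $\Xi^n$ are locally equicontinuous, and by \eqref{E2} they converge locally uniformly to some $\Xi$. Then $a^n\to a=a_0+\tau p-\Xi$ in every $L^r_\loc$, and \eqref{mom} holds in the limit. The bound \eqref{E1} on $\eta^*$, the bound on $\Xi$ and the integral bound in \eqref{E2} are preserved by Fatou's lemma.

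\step{Step 2. The energy equation.} We do not yet know that $b^n$ converges in $L^2_\loc$, so we approximate the energy by entropies that are bounded in $B$. Put $\Pi:=P-\frac12P^2$. As $k\to0$, we have $h_k=P+O(k^2)$ and $h_k'=1-k^2\Pi+O(k^4)$ in $C^2[0,10]$. Choose
$$
\alpha=\vartheta_9h_k'+(1-\vartheta_9)(1-k^2\Pi),\qquad \beta=\vartheta_9h_k+(1-\vartheta_9)P .
$$
Then
\begin{gather*}
|\beta'-\alpha|\leq Ck^2P^2\,\mathbf 1_{P\geq9},\qquad \Big|\alpha'+k^2\frac{1-P}P\beta\Big|\leq Ck^4\,\mathbf 1_{9\leq P\leq10},\\
|\nabla\psi|\leq Ck\,(|\nabla P|+|\nabla B|).
\end{gather*}
By Theorem~\ref{grad}, $(P^n)^2|\nabla P^n|\mathbf 1_{P^n\geq9}$ is bounded in $L^1_\loc$. Take the real part of \eqref{pair}, divide by $-k^2$, and let $n\to\infty$ using \eqref{visc}. We obtain
\begin{multline*}
\del_\ell\frac{1-\alpha\cos kB}{k^2}+\del_\theta\frac{\beta\sin kB}k\\
=\alpha B\,\frac{\sin kB}k+\frac\beta P\cos kB\,\big(2P(1-P)-PA\big)+O(k),
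\end{multline*}
where $O(k)$ is meant in the sense of measures. Since $B\in L^2_\loc$, dominated convergence as $k\to0$ gives
$$
(\Pi+\tfrac12B^2)_\ell+(PB)_\theta=B^2+2P(1-P)-PA .
$$
In the original variables this is
\begin{equation}\label{en2}
\big(p-\tfrac12\tau^2p^2+\tfrac12b^2\big)_\tau+(pb)_\theta+\tau p^2+pa=0 .
\end{equation}
By \eqref{mom}, $\frac12((a-\tau p)^2)_\tau=\tau p^2-pa$. Adding this identity to \eqref{en2} gives \eqref{en}.

Let $(b^n)^2$ converge weakly to $b^2+\ee$, where $\ee\geq0$ is a measure. For the approximate solutions, the left-hand side of \eqref{en2} equals $\eps\tau^{-2}\Lambda p^n+S^n$, which tends to zero in $\mathcal D'$. Comparing with \eqref{en2}, we get $\del_\tau\ee=0$. Thus $\ee=d\tau\otimes\ee_0$ for a measure $\ee_0\geq0$ on $\TT$.

\step{Step 3. The initial data.} Passing to the limit in \eqref{E3} in the sense of distributions, we have for a.e. $\tau<\tau_1$
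\begin{multline}\label{E3lim}
\int_\TT\big(\eta_0+\tfrac12\hat b^2\big)\,d\theta+\tfrac12\ee_0(\TT)+2\int_0^\tau\sigma\|\hat p\|^2d\sigma\\
\leq\int_\TT\eta(U_0)\,d\theta+\tfrac12\tau^2\|\hat p\|^2+C\sqrt\tau+C\|\bar U\|_{C^1}\tau .
\end{multline}
Average over $s<\tau<2s$ and let $s\to0$. The average of $\tau^2\|\hat p\|^2$ tends to zero, because $\int_0^{\tau_1}\sigma\|p\|^2d\sigma<\infty$. Then let $\bar U\to U_0$ in $L^2(\TT)$. We find that $\ee_0=0$, so that $b^n\to b$ in $L^2_\loc$.

We also have $|\hat p|+|\log(p/\bar p)|\leq C(\eta_0+\sqrt{\eta_0})$ and $a-a_0=\tau p-\Xi$. So the same argument shows that the averages over $(s,2s)$ of
$$
W(\tau):=\int_\TT\big(|p-p_0|+|\log(p/p_0)|+|u-u_0|^2\big)\,d\theta
$$
tend to zero with $s$. At time $t$, the integral of the same quantity over $|x|<\rho$ equals $t^2\int_{t/\rho}^\infty\sigma^{-3}W\,d\sigma$. By \eqref{E1} and a dyadic decomposition, it tends to zero with $t$. This is the first part of (b).

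Suppose now that $U_0$ has bounded variation. In \eqref{E3lim} take for $\bar U$ the mollification of $U_0$ at a dyadic scale comparable to $\sqrt\tau$. Then $\int_\TT\eta(U_0)\,d\theta+\|\bar U\|_{C^1}\tau\leq C\sqrt\tau$. Hence $I(\tau):=\int_0^\tau\sigma\|p\|^2d\sigma$ satisfies $I-\frac12\tau I'\leq C\sqrt\tau$. Integrating $(\tau^{-2}I)'\geq-C\tau^{-5/2}$ from $\tau$ to $\tau_1$ gives $I\leq C\sqrt\tau$. With \eqref{E1} we get $\int_s^{2s}\|p\|\|u\|\,d\tau\leq Cs^{1/4}$, so $pu$ is integrable in $(\tau,\theta)$ near $\tau=0$. Together with the fact that $p,u\in L^2_\loc(\RR^2)$, proved in Step~5, this completes (b).

\step{Step 4. The entropy inequality.} Dividing \eqref{reg} by $p^n$, we see that
$$
X^n:=\Big(\log p^n-\tau a^n-\tfrac34\eps(\log p^n)_\tau,\ \ b^n-\eps\tau^{-2}(\log p^n)_\theta\Big)
$$
has divergence $d^n-2a^n-\eps/(2\tau^2)$ in the variables $(\tau,\theta)$. This divergence is bounded in $L^1_\loc$, and $\eps\nabla\log p^n\to0$ in $L^2_\loc$. The functions $\log p^n$ are bounded in $L^1_\loc$ and converge a.e., and their positive parts converge strongly. So $\log p^n\rightharpoonup\log p-\mm$ for a measure $\mm\geq0$, and
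$$
X^n\rightharpoonup X:=X^0-(\mm,0),\qquad X^0:=(\log p-\tau a,\,b).
$$
Since $d^n\geq0$, inequality \eqref{entp} holds with $\log p-\mm$ in place of $\log p$.

To locate $\mm$, write $D=(\del_\tau,\del_\theta)$. The uniform convergence of $\Xi^n$ gives
$$
X^n\cdot D\Xi^n=\dv(\Xi^nX^n)-\Xi^n\dv X^n\ \to\ \dv(\Xi X)-\Xi\dv X\qquad\text{in }\mathcal D' .
$$
The left-hand side converges in $L^1_\loc$ to $X^0\cdot D\Xi$, because $p^n\log p^n$, $p^na^n$ and $(b^n)^2$ converge strongly. Let $\Xi_h$ and $p_h=\del_\tau\Xi_h$ be mollifications at scale $h$. Since $\Xi_h\to\Xi$ locally uniformly, the same identity shows that $X\cdot D\Xi_h\to X^0\cdot D\Xi$ in $\mathcal D'$. For a test function $\varphi\geq0$, therefore,
$$
\limsup_{h\to0}\int\varphi\,p_h\,d\mm=\limsup_{h\to0}\int\varphi\,X^0\cdot(D\Xi_h-D\Xi)\,d\tau\,d\theta\leq0 .
$$
In the last inequality we used Fatou's lemma for the term $p_h(\log p)_-$, and $L^2$ convergence for the other terms. By Fatou's lemma again, $\liminf_{h\to0}p_h=0$ $\mm$-a.e. So $\mm$ is concentrated on $\mathcal V$.

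As $d\xi=\tau^{-3}d\tau\,d\theta$, the measure in Theorem~\ref{main} is $\tau^{-3}\mm$. By \eqref{E1} it has finite mass near the origin.

\step{Step 5. The origin.} By \eqref{E1}, $E$ and $\log p$ are integrable on the unit disc. In particular, $a_1:=a/\tau$ belongs to $L^2(d\ell\,d\theta)$ on $\{\ell>0\}$. Put $v:=p-a_1$. The first equation in \eqref{mom} says that $v_\ell=a_1$. Hence
\begin{equation}\label{v}
\|v(\ell)\|=o(\sqrt\ell)\quad\text{as }\ell\to\infty,\qquad pa_1=a_1^2+\tfrac12(v^2)_\ell .
\end{equation}
Since $d\xi=e^{-2\ell}d\ell\,d\theta$, it follows that $p\in L^2_\loc(\RR^2)$.

We have shown that, in $\RR^2\setminus\{0\}$,
$$
\dv_\xi(p\,{\rm Id}-u\otimes\xi)+2u=0,\qquad \dv_\xi(pu-\xi E)+2E=0,
$$
and that \eqref{entxi} holds there. Let $\chi_j$ equal $1$ for $\ell\leq j$, equal $0$ for $\ell\geq2j$, and be affine in $\ell$ in between. Use test functions $\varphi\chi_j$ with $\varphi\in C_c^\infty(\RR^2)$, smoothing $\chi_j$ in the case of \eqref{entxi}. We have $\nabla_\xi\chi_j\to0$ in $L^2$ and $|\xi||\nabla_\xi\chi_j|\leq1/j$. So all terms containing $\nabla_\xi\chi_j$ tend to zero, except possibly
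$$
\varphi(0)\int pu\cdot\nabla_\xi\chi_j\,d\xi=\frac{\varphi(0)}j\int_j^{2j}\!\!\int_\TT pa_1\,d\theta\,d\ell .
$$
This term also tends to zero, by \eqref{v}. The three relations therefore hold in $\mathcal D'(\RR^2)$. This gives (a) and (c), and completes the proof of Theorem~\ref{main}.\qed

\section{Boundary Riemann problem and further remarks}

Let $\Omega=\{0<\theta<\Theta\}$ be a sector with $0<\Theta<2\pi$, whose sides are rigid walls. The condition that $u$ is tangent to the walls is understood weakly. Scalar test functions need not vanish on $\del\Omega$, and vector test functions are only required to be tangent to $\del\Omega$.

\begin{theorem}[Riemann problem in a wedge]\label{wedge}
For every $\Theta\in(0,2\pi)$ and all bounded measurable data on $(0,\Theta)$ with $\inf p_0>0$, the system \eqref{PG} with rigid walls has a self-similar solution with the properties of Theorem~\ref{main}, where $\RR^2$ is replaced by $\overline\Omega$.
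\end{theorem}

\begin{proof}
Extend $p_0,a_0$ as even functions and $b_0$ as an odd function on $\RR/2\Theta\mathbb Z$, and use an even mollifier. The length of $\TT$ played no role above. The fixed point map of Section~3 preserves even functions, so we obtain a limit with $p,a,\mm$ even and $b$ odd.

A scalar test function on $\overline\Omega$, or the radial component of a vector test function, extends to an even Lipschitz function of $\theta$. The angular component of a tangent test field vanishes on the walls, so it extends to an odd Lipschitz function. The weak formulations on the circle thus give those in $\overline\Omega$; for the entropy inequality we mollify in $\theta$ first. The vertex is treated as in Step~5 of Section~6.
\end{proof}

Theorem~\ref{wedge} applies when a plane shock of any strength meets a ramp or a convex corner of any angle. This includes the angles for which regular reflection is impossible and a Mach reflection is expected.

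The method does not identify the wave pattern, and we do not prove uniqueness or boundedness of the solution. We also leave open whether the measure $\mm$ can always be omitted from \eqref{entxi}.

\end{document}
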